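\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\vs}{\vspace{2mm}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ol}[1]{\overline{#1}}

\title[Chevalley groups detect primitive words]{Finite Chevalley groups of any fixed type detect primitive words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2015, Puder and Parzanchevski proved that a word in a free group is primitive, i.e.\ belongs to a basis, if it induces the uniform measure on every symmetric group. They asked which other families of groups have this property. We show that the groups ${\rm PSL}_2(\FF_p)$, $p$ prime, have it. So do the groups ${\rm SL}_2(\FF_{2^k})$, and more generally the Chevalley groups of any one type, taken either over the prime fields or over the finite fields of any one characteristic. For ${\rm PSL}_2(\FF_p)$ a single statistic is enough: a word is primitive exactly when, for every $p$, it has on average one fixed point on the projective line. The same families detect free factors. Our proof studies the powers of $p$ in the denominators of word measures. Its main step uses a suitable ordering of the letters to degenerate a word map to a product of maps in one variable.
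\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background: word measures and primitivity}

Let $F_r$ be the free group on $x_1,\ldots,x_r$, and let $H$ be a finite group. Substituting independent uniformly random elements of $H$ into a word $w\in F_r$ gives a random element of $H$, whose law is the \emph{word measure} of $w$. We say that $w$ is \emph{uniform on $H$} if this law is uniform. Automorphisms of $F_r$ permute the set ${\rm Hom}(F_r,H)$, so they preserve word measures. Hence a \emph{primitive} word, meaning a member of some basis of $F_r$, is uniform on every finite group.

\vs

The converse was proved by Puder \cite{P} for $r=2$, and by Puder and Parzanchevski \cite{PP} for all $r$. They showed that a non-primitive word already fails to be uniform on the symmetric group $S_n$ for large $n$, because its average number of fixed points differs from $1$. An equivalent form of the converse, about profinite completions, was later reproved by Wilton \cite{Wi} and by Garrido and Jaikin-Zapirain \cite{GJ}. At the end of \cite{PP} it is asked which other families of groups can take the place of the symmetric groups.

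\vs

For groups of Lie type, Ernst-West, Puder and Seidel \cite{EPS} studied ${\rm GL}_N(\FF_q)$ with $q$ fixed and $N\to\infty$, and showed that these groups detect primitivity in $F_2$. In bounded Lie rank, the known results concern \emph{approximate} uniformity as $q\to\infty$; see Bandman and Kunyavski\u{\i} \cite{BK} for ${\rm SL}_2$, and Larsen, Shalev and Tiep \cite{LST} in general. Approximate uniformity does not imply primitivity, as the commutator shows \cite{GS}. Recently it was proved in \cite{Ind} that two words whose values are independent in every finite group lie in complementary free factors. Following a question of Lubotzky, it is conjectured there that the groups ${\rm SL}_2(\FF_p)$ suffice for this. To our knowledge, no family of bounded Lie rank has been shown to detect even primitivity.

\subsection{The main result}

Throughout, $G$ is a split connected reductive group over $\ZZ$ which is not a torus, for example ${\rm SL}_2$, ${\rm GL}_m$, ${\rm Sp}_{2m}$ or $E_8$. For a prime power $q$ we write $G(q)=G(\FF_q)$, and we let $\ol{G}(q)$ be the quotient of $G(q)$ by the $\FF_q$-points of the center of $G$. For $G={\rm SL}_2$ this is ${\rm PSL}_2(\FF_q)$. All untwisted finite simple groups of Lie type arise in this way. By a \emph{test set} we mean
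\begin{itemize}
\item a set of primes of natural density $1$, or
\item the set $\{q_0^k : k\ge1\}$ of powers of a single prime power $q_0$.
\end{itemize}

\begin{theorem}[main result: detection of primitivity]
\label{thm:main}
Fix $G$ and a test set $\mathcal{Q}$. For $w\in F_r$ the following are equivalent.
\begin{enumerate}
\item $w$ is primitive.
\item $w$ is uniform on $G(q)$ for all $q\in\mathcal{Q}$.
\item $w$ is uniform on $\ol{G}(q)$ for all $q\in\mathcal{Q}$.
\end{enumerate}
\end{theorem}

Density $1$ cannot be replaced by any smaller density. Indeed, for a prime $\ell\ge5$ the non-primitive word $x_1^\ell$ is uniform on ${\rm SL}_2(\FF_p)$ whenever $\ell\nmid p(p^2-1)$, and these primes $p$ have density $(\ell-3)/(\ell-1)$. A similar example is noted in \cite{Ind}.

\vs

We need the probability of only one event. Fix a split maximal torus $T$ of $G$ and opposite Borel subgroups $B_+,B_-$ containing it, and let $\Omega=B_-B_+$ be the big Bruhat cell. Let $P_w(q)$ be the probability that a random value of $w$ in $G(q)$ lies in $\Omega(q)$. For a tuple of words $\mathbf{w}$, let $\rho(\mathbf{w})$ be the least rank of a free factor containing all of its entries.

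\begin{theorem}[the big cell suffices]
\label{thm:cell}
Let $w\in F_r$.
\begin{enumerate}
\item If $w$ is neither trivial nor primitive, then every prime power $q_0$ has a power $q$ such that the integer $|G(q)|^{\rho(w)}P_w(q)$ is not divisible by $q$.
\item If $P_w(q)=|\Omega(q)|/|G(q)|$ for all $q$ in a test set, then $w$ is primitive.
\end{enumerate}
\end{theorem}

For ${\rm SL}_2$ this gives an analog of the fixed point criterion of \cite{PP}.

\begin{corollary}[fixed points on the projective line]
\label{cor:fix}
Let $\mathcal{Q}$ be a test set. A word is primitive if and only if, for every $q\in\mathcal{Q}$, its random value in ${\rm PSL}_2(\FF_q)$ has on average exactly one fixed point on $\mathbb{P}^1(\FF_q)$.
\end{corollary}

The method also applies to tuples. An $l$-tuple of words induces a measure on $H^l$ in the evident way.

\begin{theorem}[detection of free factors]
\label{thm:tuples}
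Fix $G$ and a test set $\mathcal{Q}$.
\begin{enumerate}
\item If two $l$-tuples $\mathbf{w},\mathbf{w}'$ induce the same measure on $\ol{G}(q)^l$ for all $q\in\mathcal{Q}$, then $\rho(\mathbf{w})=\rho(\mathbf{w}')$.
\item An $l$-tuple of words induces the uniform measure on $\ol{G}(q)^l$ for all $q\in\mathcal{Q}$ if and only if it extends to a basis of $F_r$.
\end{enumerate}
\end{theorem}

Our arguments do not use the theorem of Puder and Parzanchevski, so they give a new proof of it.

\subsection{Reduction to an ordering problem}

Suppose that $w$ lies in no proper free factor, and consider the affine variety
$$
X_w=\{g\in G^r : w(g)\in\Omega\}.
$$
If $w$ is uniform, then $|X_w(\FF_q)|=|G(q)|^{r-1}|\Omega(q)|$, which is divisible by $q$. So it is enough to show that this divisibility fails for some $q$.

\vs

The variety $X_w$ is the non-vanishing locus of a matrix coefficient of $w(g)$. This coefficient is a sum over states, with one basis vector inserted between each two consecutive letters of $w$. Any total ordering of the $2r$ letters $x_j^{\pm1}$ defines an action of $\Gm$ on $G^r$ for which exactly one state has highest weight. The term of that state is a product of functions of one variable $g_j$ at a time, so the points where it does not vanish are easy to study.

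\vs

We shall see that this term has the property we need if, in the Whitehead graph of $w$, every letter has both an earlier and a later neighbor. The ordering problem is to achieve this by a change of basis. It can be solved whenever $w$ is not primitive; see Thm.\ref{thm:ordering}.

\subsection{Outline of the argument}

In \S\ref{sec:problem} we state the ordering problem. In \S\ref{sec:solution} we solve it by combining two classical tools: Whitehead's cut vertex argument \cite{Wh}, and the $st$-numberings of Lempel, Even and Cederbaum \cite{LEC}.

\vs

In \S\ref{sec:applying} we pass from the highest weight term back to $X_w$. The number of points modulo $p$ is not preserved in this passage. What is preserved is the existence of a volume form that survives all powers of the Cartier operator. By Anderson's trace formula \cite{A}, such a form shows up in the zeta function modulo $p$. The idea of comparing a polynomial with its initial form through Frobenius and point counts modulo $p$ appears in Knutson's work on Frobenius splitting \cite{K}. Finally, a theorem of Serre \cite{Se} takes us from prime powers to primes.

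\section{The ordering problem for letters}
\label{sec:problem}

\subsection{The graphs of a list of words}

The $2r$ elements $x_j^{\pm1}$ are called \emph{letters}. A \emph{list} is a non-empty finite sequence $\bu$ of non-trivial elements of $F_r$, each written as a reduced word. Its \emph{length} is the sum of the lengths of its words.

\begin{definition}
\label{def:graph}
The graph $\Gamma(\bu)$ has as vertices the letters and two further symbols $0$ and $\infty$. Each word $y_1\cdots y_n$ of $\bu$ contributes $n+1$ edges $e_0,\ldots,e_n$, where $e_i$ joins $y_i^{-1}$ to $y_{i+1}$. Here we use the convention
$$
y_0^{-1}=0,\qquad y_{n+1}=\infty.
$$
The \emph{based Whitehead graph} $W(\bu)$ is obtained from $\Gamma(\bu)$ by identifying $0$ and $\infty$ to a single vertex $*$.
\end{definition}

These graphs have no loops, because the words are reduced. The occurrence $y_i$ determines one edge at the vertex $y_i$, namely $e_{i-1}$, and one edge at the vertex $y_i^{-1}$, namely $e_i$. In this way, for each letter $v$, the edges at $v$ are in bijection with the occurrences of $v^{\pm1}$ in $\bu$. In particular $\deg v=\deg v^{-1}$.

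\subsection{Two-sided orderings}

\begin{definition}
A total ordering of the vertices of $\Gamma(\bu)$ is \emph{two-sided} if $0$ is first, $\infty$ is last, and every letter is adjacent both to an earlier vertex and to a later vertex.
\end{definition}

For example, the graph of the commutator $xyx^{-1}y^{-1}$ is a path, and
$$
0<x<y^{-1}<x^{-1}<y<\infty
$$
is a two-sided ordering. The graph of the word $x\in F_1$ has no two-sided ordering.

\begin{definition}
A list is \emph{admissible} if no proper free factor of $F_r$ contains all of its words, and one of the following holds:
\begin{enumerate}
\item[(A)] it consists of a single non-primitive word;
\item[(B)] it contains the inverse of each of its words.
\end{enumerate}
\end{definition}

\begin{theorem}[ordering problem for letters]
\label{thm:ordering}
If $\bu$ is admissible, then there is an automorphism $\alpha$ of $F_r$ such that $\Gamma(\alpha(\bu))$ has a two-sided ordering.
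\end{theorem}

\section{Solution of the ordering problem}
\label{sec:solution}

\subsection{Lists of minimal length}

The next lemma is Whitehead's argument \cite{Wh}. We include the proof, since we need a based version.

\begin{lemma}[no letter is a cut vertex]
\label{lem:whitehead}
Suppose that $\bu$ lies in no proper free factor, and has minimal length in its ${\rm Aut}(F_r)$-orbit. Then $W=W(\bu)$ is connected, and so is $W-v$ for every letter $v$.
\end{lemma}

\begin{proof}
Every generator occurs in $\bu$, so every letter has positive degree. For a set $Y$ of letters, let $\delta(Y)$ be the number of edges of $W$ with exactly one endpoint in $Y$. We first show that
\begin{equation}
\label{eq:cut}
v\in Y \mbox{ and } v^{-1}\notin Y \quad\Longrightarrow\quad \delta(Y)\ge\deg v.
\end{equation}
Let $\chi$ be the indicator function of $Y$, with $\chi(*)=0$. Put $\bar y=1$ for $y=v^{\pm1}$, and $\bar y=y$ for the other letters. The rule
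$$
y\longmapsto v^{-\chi(y)}\,\bar y\,v^{\chi(y^{-1})}
$$
inverts $v$ and multiplies the other generators by powers of $v$, so it defines an automorphism. In the image of a word, the occurrences of $v^{\pm1}$ are deleted, and the edge $e_i$ inserts $v^{\chi(y_i^{-1})-\chi(y_{i+1})}$. So the length of the list increases by at most $\delta(Y)-\deg v$. Minimality gives \eqref{eq:cut}.

\vs

Suppose that $K$ is a component of $W$ not containing $*$. As $\delta(K)=0$, \eqref{eq:cut} shows that $K$ is closed under inversion. In each word of $\bu$ we have $y_1\notin K$, because $y_1$ is adjacent to $*$. If $y_i\notin K$, then $y_i^{-1}\notin K$, and so $y_{i+1}\notin K$. Hence the letters of $K$ never occur, which is a contradiction. Thus $W$ is connected.

\vs

Now suppose that $K$ is a component of $W-v$ not containing $*$. All edges leaving $K$ go to $v$. Since $W$ is connected, $v$ has an edge to $K$ and an edge to the component of $*$. So $0<\delta(K)<\deg v$. If $v^{-1}\notin K$, then $\delta(K\cup\{v\})=\deg v-\delta(K)<\deg v$, contrary to \eqref{eq:cut}. If $v^{-1}\in K$, then $\delta(K)<\deg v^{-1}$, contrary to \eqref{eq:cut} for the letter $v^{-1}$.
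\end{proof}

\subsection{Existence of a two-sided ordering}

\begin{theorem}[$st$-numberings; \cite{LEC}]
\label{thm:st}
Let $s,t$ be adjacent vertices of a finite $2$-connected graph. The vertices can be totally ordered so that $s$ is first, $t$ is last, and every other vertex has an earlier and a later neighbor.
\end{theorem}

\begin{proof}[Proof of Thm.\ref{thm:ordering}]
Automorphisms preserve admissibility, so we may assume that $\bu$ has minimal length in its orbit. Let $W=W(\bu)$, and let $\Gamma^+$ be $\Gamma(\bu)$ with an extra edge joining $0$ to $\infty$. This edge is not incident to any letter. By Thm.\ref{thm:st}, it therefore suffices to show that $\Gamma^+$ is $2$-connected.

\vs

Contracting the extra edge turns $\Gamma^+$ into $W$. So Lem.\ref{lem:whitehead} shows that $\Gamma^+$ is connected, and stays connected when a letter is deleted. It remains to consider deleting $0$ or $\infty$.

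\vs

In case (B), each of $0$ and $\infty$ is adjacent to all the neighbors of $*$ in $W$. So deleting either one leaves a graph with the same adjacencies as $W$, which is connected.

\vs

In case (A), let $\bu=(y_1\cdots y_n)$. It is enough to show that $W-*$ is connected. The only edges at $*$ go to $y_1$ and $y_n^{-1}$. If $W-*$ is disconnected, it therefore has exactly two components, one containing $y_1$ and the other $y_n^{-1}$. If either component had a second vertex, then $y_1$ or $y_n^{-1}$ would be a cut vertex of $W$, contrary to Lem.\ref{lem:whitehead}. So $W-*$ has no edges, which means that $n=1$. Then the word is primitive, contrary to (A).
\end{proof}

\section{From orderings to point counts}
\label{sec:applying}

In \S\S\ref{subsec:cartier}--\ref{subsec:top} we work over a fixed finite field $\Bbbk=\FF_{q_0}$ of characteristic $p$.

\subsection{The Cartier operator}
\label{subsec:cartier}

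Let $U$ be a smooth irreducible affine variety of dimension $d$ over $\Bbbk$, and let $\omega(U)$ be the space of regular $d$-forms on $U$. Write $q_0=p^e$, and let $C$ be the $e$-th iterate of the Cartier operator on rational $d$-forms; see \cite[\S1.3]{BrK}. It is additive and satisfies
\begin{equation}
\label{eq:semilinear}
C(f^{q_0}\eta)=f\,C(\eta)
\end{equation}
for rational functions $f$. In particular it is $\Bbbk$-linear. It preserves regularity on every open set, and it is compatible with isomorphisms and with extension of scalars to $\ol{\Bbbk}$. Recall the zeta function
$$
Z(U,t)=\exp\Big(\sum_{k\ge1}|U(\FF_{q_0^k})|\,\frac{t^k}{k}\Big)\in1+t\,\ZZ[[t]].
$$

\begin{theorem}[Anderson's trace formula, for the trivial module; \cite{A}]
\label{thm:anderson}
There is a finite-dimensional $C$-stable subspace $E\subset\omega(U)$ such that every form in $\omega(U)$ is sent into $E$ by some power of $C$. For such $E$, the reduction of $Z(U,t)$ modulo $p$ equals $\det(1-tC\,|\,E)^{(-1)^{d-1}}$.
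\end{theorem}

\begin{definition}
We call $U$ \emph{persistent} if some form in $\omega(U)$ is not killed by any power of $C$.
\end{definition}

A non-empty affine open subset of a persistent variety is persistent, since restriction of forms is injective.

\begin{lemma}[persistence and point counts]
\label{lem:count}
\begin{enumerate}
\item If $p$ does not divide $|U(\Bbbk)|$, then $U$ is persistent.
\item If $U$ is persistent, then $C^a\eta=\eta$ for some $a\ge1$ and some non-zero $\eta\in\omega(U)$.
\item If $U$ is persistent, then $q\nmid|U(\FF_q)|$ for some power $q$ of $q_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Thm.\ref{thm:anderson}, the following are equivalent: $U$ is persistent; $C$ is not nilpotent on $E$; $Z(U,t)\not\equiv1\pmod p$. Part (1) follows, because $|U(\Bbbk)|$ is the coefficient of $t$ in $Z(U,t)$. Part (2) follows because $E$ is a finite set.

\vs

For (3), suppose that $|U(\FF_{q_0^k})|=q_0^kM_k$ with $M_k\in\ZZ$ for all $k$. The coefficient of $t^n$ in $\exp(\sum_kM_kt^k/k)$ lies in $\frac1{n!}\ZZ$. So the coefficient of $t^n$ in $Z(U,t)$ is an integer lying in $\frac{q_0^n}{n!}\ZZ$. For $n\ge1$ the exponent of $p$ in $n!$ is less than $n$, so this integer is divisible by $p$. Thus $Z(U,t)\equiv1\pmod p$, and $U$ is not persistent.
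\end{proof}

Now let $\Gm$ act on a smooth, geometrically irreducible affine variety $X$. A function or form $\phi$ has \emph{weight} $m$ if $z^*\phi=z^m\phi$ for all $z\in\ol{\Bbbk}^\times$. On a $\Gm$-stable affine open set, every regular function or form is a finite sum of components of distinct weights. If $\eta$ has weight $m$, then \eqref{eq:semilinear} gives $z^*C\eta=C(z^m\eta)=z^{m/q_0}C\eta$. Hence
\begin{equation}
\label{eq:weight}
\mbox{$C\eta$ has weight $m/q_0$ if $q_0\mid m$, and $C\eta=0$ otherwise.}
\end{equation}

\begin{lemma}[passing from the top component]
\label{lem:degeneration}
Let $f$ be a non-zero regular function on $X$, and let $f_0$ be its non-zero component of highest weight. If $\{f_0\ne0\}$ is persistent, then so is $\{f\ne0\}$.
\end{lemma}

\begin{proof}
By Lem.\ref{lem:count}.(2), there is a non-zero regular form $\eta$ on $\{f_0\ne0\}$ with $C^a\eta=\eta$. Below, $b$ is a positive multiple of $a$, and $Q=q_0^b$.

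\vs

For large $b$, \eqref{eq:weight} shows that $C^b$ kills all components of $\eta$ of non-zero weight. So $\eta=C^b\eta$ has weight $0$. Also, for large $b$ the form $f_0^Q\eta$ is regular on $X$. Therefore
$$
\theta:=f_0\,\eta=C^b(f_0^Q\eta)
$$
is regular on $X$. It is non-zero, and it has the same weight $m$ as $f_0$.

\vs

Consider the regular form $\theta/f$ on $\{f\ne0\}$. For every $b$ we have
$$
C^b(\theta/f)=C^b(f^{Q-1}\theta)/f.
$$
The form $f^{Q-1}\theta$ is the sum of $f_0^{Q-1}\theta=f_0^Q\eta$, which has weight $Qm$, and of components of smaller weight. By \eqref{eq:weight}, its image under $C^b$ is the sum of $\theta$ and of components of weight less than $m$. This image is non-zero. So no power of $C$ kills $\theta/f$.
\end{proof}

\subsection{Four matrix coefficients}

Let $\nu\ge1$ be the number of positive roots of $G$. Recall that $|\Omega(q)|=q^\nu|B_+(q)|$, and that $q^\nu$ divides $|G(q)|$. Let $\gamma:\Gm\to T$ be the sum of the positive coroots. It pairs positively with every positive root.

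\vs

Let $V=\bigwedge^\nu{\rm Lie}(G)$. Choose a basis of ${\rm Lie}(G)$ consisting of root vectors and a basis of ${\rm Lie}(T)$, and give $V$ the basis of wedge products. Let $v_+$ be the product of the positive root vectors, and $v_-$ that of the negative ones. They have $\gamma$-weights $M$ and $-M$ for some $M>0$. The $\gamma$-weight of every other basis vector lies strictly between these two values. For signs $a,b\in\{+,-\}$, define a regular function on $G$ by
$$
D_{ab}(g)=\mbox{the coefficient of $v_a$ in $gv_b$}.
$$

\begin{lemma}[the zeros of $D_{ab}$]
\label{lem:zeros}
We have $D_{ab}(g)\ne0$ if and only if $gB_bg^{-1}$ is opposite to $B_{-a}$. Consequently $\Omega=\{D_{++}\ne0\}$, and
\begin{equation}
\label{eq:inverse}
D_{ab}(g^{-1})\ne0\iff D_{-b,-a}(g)\ne0.
\end{equation}
\end{lemma}

\begin{proof}
The line through $v_b$ is stable under $B_b$. The span of the basis vectors other than $v_a$ is stable under $B_{-a}$. So both conditions depend only on the double coset $B_{-a}\,g\,B_b$. By the Bruhat decomposition we may assume that $g$ normalizes $T$. Then $gv_b$ is a non-zero multiple of the product of the root vectors of $gB_bg^{-1}$, and both conditions say that $gB_bg^{-1}=B_a$. For \eqref{eq:inverse}, observe that both sides say that $gB_{-a}g^{-1}$ is opposite to $B_b$.
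\end{proof}

\begin{lemma}[the count in one variable]
\label{lem:one}
For all signs $a,b$, the number of $\Bbbk$-points of
$$
Y_{ab}=\{g\in G : D_{ab}(g)\,D_{-a,-b}(g)\ne0\}
$$
is not divisible by $p$.
\end{lemma}

\begin{proof}
For $\sigma$ in the Weyl group, let $A_\sigma$ be the $0$--$1$ matrix, indexed by the $\Bbbk$-rational Borel subgroups, which records the pairs in relative position $\sigma$. Let $A=A_{\sigma_0}$, where $\sigma_0$ is the longest element. Thus $A$ records the opposite pairs. By Iwahori's relations \cite{Iw}, $A$ is a product of $\nu$ matrices $A_s$ with $s$ a simple reflection, and
$$
A_sA=(q_0-1)A+q_0A_{s\sigma_0}\equiv-A\pmod p.
$$
Hence $A^2\equiv(-1)^\nu A$, and $A^3\equiv A\pmod p$.

\vs

The map $g\mapsto(gB_bg^{-1},gB_{-b}g^{-1})$ sends $G(\Bbbk)$ onto the set of opposite pairs $(B',B'')$ of rational Borel subgroups. Its fibers are cosets of $T(\Bbbk)$. By Lem.\ref{lem:zeros}, $g$ lies in $Y_{ab}$ exactly when consecutive members of the sequence $B_{-a},B',B'',B_a$ are opposite. So $|Y_{ab}(\Bbbk)|$ is $|T(\Bbbk)|$ times the $(B_{-a},B_a)$-entry of $A^3$. That entry is $1$ modulo $p$, and $|T(\Bbbk)|$ is a power of $q_0-1$.
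\end{proof}

\subsection{The top component of a word}
\label{subsec:top}

For a list $\bu$ in $F_r$, define a scheme of finite type over $\ZZ$ by
$$
X_\bu=\{g\in G^r : u(g)\in\Omega\mbox{ for every word $u$ of }\bu\}.
$$
Its number of $\FF_q$-points does not change when an automorphism of $F_r$ is applied to $\bu$.

\begin{proposition}[failure of divisibility]
\label{prop:key}
If $\bu$ is admissible, then $q\nmid|X_\bu(\FF_q)|$ for some power $q$ of $q_0$.
\end{proposition}

\begin{proof}
By Thm.\ref{thm:ordering}, we may assume that $\Gamma(\bu)$ has a two-sided ordering. Let $h(v)\in\ZZ$ be the position of the vertex $v$ in this ordering. Over $\Bbbk$, the variety $X_\bu$ is the non-vanishing locus of the function
$$
f(g)=\prod_{u\in\bu}D_{++}(u(g))
$$
on $G^r$. By Lem.\ref{lem:count}.(3), it is enough to show that this locus is persistent.

\vs

{\bf [the action]} Let $z\in\Gm$ act on $G^r$ by
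$$
g_j\longmapsto\gamma(z)^{h(x_j)}\,g_j\,\gamma(z)^{-h(x_j^{-1})},\qquad j=1,\ldots,r.
$$
Then $y(z\cdot g)=\gamma(z)^{h(y)}\,y(g)\,\gamma(z)^{-h(y^{-1})}$ holds for every letter $y$, positive or negative.

\vs

{\bf [the top component]} Let $u=y_1\cdots y_n$ be a word of $\bu$. With the convention of Def.\ref{def:graph}, put
$$
d_i=h(y_{i+1})-h(y_i^{-1})\ne0,\qquad\varepsilon_i={\rm sign}(d_i),\qquad i=0,\ldots,n.
$$
Note that $\varepsilon_0=\varepsilon_n=+$. We have
$$
u(z\cdot g)=\gamma(z)^{h(y_1)}\,y_1(g)\,\gamma(z)^{d_1}\,y_2(g)\cdots\gamma(z)^{d_{n-1}}\,y_n(g)\,\gamma(z)^{-h(y_n^{-1})}.
$$
Apply $D_{++}$ and expand in the basis of $V$. The two outer factors contribute a fixed power of $z$. The operator $\gamma(z)^{d_i}$ is diagonal, and its highest power of $z$, namely $z^{|d_i|M}$, occurs only at the basis vector $v_{\varepsilon_i}$. So the coefficient of the highest possible power of $z$ in $D_{++}(u(z\cdot g))$ is
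\begin{equation}
\label{eq:top}
\prod_{i=1}^nD_{\varepsilon_{i-1}\varepsilon_i}(y_i(g)).
\end{equation}
This function is non-zero, because each factor is non-zero and $G^r$ is irreducible. Hence the top component $f_0$ of $f$ is the product of the functions \eqref{eq:top} over the words of $\bu$.

\vs

{\bf [the type of an occurrence]} Fix a generator $x_j$. Each occurrence of $x_j^{\pm1}$ in $\bu$ determines one edge at the vertex $x_j$ and one edge at the vertex $x_j^{-1}$. Define its \emph{type} $(a,b)\in\{+,-\}^2$ as follows:
\begin{align*}
a=+&\iff\mbox{its edge at $x_j$ leads to an earlier vertex},\\
b=+&\iff\mbox{its edge at $x_j^{-1}$ leads to a later vertex}.
\end{align*}
We claim that the factor of \eqref{eq:top} belonging to this occurrence has the same zeros as $D_{ab}(g_j)$. If $y_i=x_j$, then the two edges are $e_{i-1}$ and $e_i$ respectively. So $(a,b)=(\varepsilon_{i-1},\varepsilon_i)$, and the claim is clear. If $y_i=x_j^{-1}$, then the two edges are $e_i$ and $e_{i-1}$ respectively. So $(a,b)=(-\varepsilon_i,-\varepsilon_{i-1})$, and the claim follows from \eqref{eq:inverse}.

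\vs

{\bf [using the ordering]} Since the ordering is two-sided, both values of $a$ and both values of $b$ appear among the types of the occurrences of $x_j^{\pm1}$. A subset of $\{+,-\}^2$ which projects onto both factors contains a pair of the form $(a,b),(-a,-b)$. Choose such a pair for each $j$, and call it $(a_j,b_j),(-a_j,-b_j)$. By the claim, $\{f_0\ne0\}$ is a non-empty affine open subset of
$$
Y=Y_{a_1b_1}\times\cdots\times Y_{a_rb_r}.
$$
By Lem.\ref{lem:one}, $p$ does not divide $|Y(\Bbbk)|$. So $Y$ is persistent by Lem.\ref{lem:count}.(1), and hence so is $\{f_0\ne0\}$. Now Lem.\ref{lem:degeneration} shows that $\{f\ne0\}$ is persistent.
\end{proof}

\subsection{Proofs of the main results}

To handle prime fields we use the following consequence of the Chebotarev density theorem.

\begin{theorem}[{Serre \cite[Thm.1.3]{Se}}]
\label{thm:serre}
Let $X,X'$ be schemes of finite type over $\ZZ$. Suppose that $|X(\FF_p)|=|X'(\FF_p)|$ for a set of primes $p$ of density $1$. Then $|X(\FF_{p^k})|=|X'(\FF_{p^k})|$ for all sufficiently large primes $p$ and all $k\ge1$.
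\end{theorem}

\begin{corollary}
\label{cor:compare}
Let $\bu$ be admissible. Let $X'$ be a scheme of finite type over $\ZZ$ such that $q$ divides $|X'(\FF_q)|$ for every prime power $q$. Then every test set contains some $q$ with $|X_\bu(\FF_q)|\ne|X'(\FF_q)|$.
\end{corollary}

\begin{proof}
Otherwise the two counts agree at all powers of some prime power $q_0$, either by the definition of a test set or by Thm.\ref{thm:serre}. This contradicts Prop.\ref{prop:key}.
\end{proof}

A uniformly random homomorphism on $F_r$ restricts to a uniformly random homomorphism on each free factor. So the measures induced by a tuple $\mathbf{w}$ may be computed in a free factor of rank $\rho(\mathbf{w})$ containing it. The tuple lies in no proper free factor of that group. Note also that $\Omega$ is invariant under the center of $G$. So whether an element of $G(q)$ lies in $\Omega(q)$ depends only on its image in $\ol{G}(q)$.

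\begin{proof}[Proof of Thm.\ref{thm:cell}]
Let $w$ be neither trivial nor primitive, and put $\rho=\rho(w)\ge1$. Regard $w$ as an element of a free factor $F_\rho$. It is not primitive there, so $\bu=(w)$ is an admissible list in $F_\rho$. We have
$$
|X_\bu(\FF_q)|=|G(q)|^\rho P_w(q).
$$
Thus part (1) is Prop.\ref{prop:key}. If $P_w(q)=|\Omega(q)|/|G(q)|$, then $X_\bu$ has as many $\FF_q$-points as $X'=G^{\rho-1}\times\Omega$. By Cor.\ref{cor:compare}, this cannot hold throughout a test set. Finally, the trivial word has $P_w(q)=1$, whereas $\Omega(q)\ne G(q)$. This proves part (2).
\end{proof}

\begin{proof}[Proof of Thm.\ref{thm:main}]
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. If (3) holds, then $P_w(q)=|\Omega(q)|/|G(q)|$ for all $q\in\mathcal{Q}$. So $w$ is primitive by Thm.\ref{thm:cell}.(2).
\end{proof}

\begin{proof}[Proof of Cor.\ref{cor:fix}]
Take $G={\rm SL}_2$, with $B_+$ and $B_-$ the stabilizers of $\infty$ and $0$ in $\mathbb{P}^1$. Then $\Omega=\{g : g(\infty)\ne0\}$. Let $\varphi$ be the average number of fixed points of $w$. Word measures are invariant under conjugation, and $G(q)$ acts $2$-transitively on $\mathbb{P}^1(\FF_q)$. So $w$ fixes $\infty$ with probability $\varphi/(q+1)$, and it sends $\infty$ to each of the other $q$ points with equal probability. Hence
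$$
P_w(q)=1-\frac1q\Big(1-\frac{\varphi}{q+1}\Big)=\frac{q}{q+1}+\frac{\varphi-1}{q(q+1)}.
$$
Since $|\Omega(q)|/|G(q)|=q/(q+1)$, the corollary follows from Thm.\ref{thm:cell}.(2) and the uniformity of primitive words.
\end{proof}

For the second half of Thm.\ref{thm:tuples} we need one more known result.

\begin{theorem}[Shpilrain \cite{Sh} and Ivanov \cite{Iv} in rank $2$; Lee \cite{Lee} in higher rank]
\label{thm:lee}
An endomorphism of a finitely generated free group which sends every primitive element to a primitive element is an automorphism.
\end{theorem}

\begin{proof}[Proof of Thm.\ref{thm:tuples}]
(1) Put $\rho=\rho(\mathbf{w})$ and $\rho'=\rho(\mathbf{w}')$, and suppose that $\rho>\rho'$. Regard $\mathbf{w}$ and $\mathbf{w}'$ as tuples in $F_\rho$ and $F_{\rho'}$. Let $\bu$ consist of the non-trivial entries of $\mathbf{w}$ and their inverses. It is an admissible list in $F_\rho$. Let $X''\subset G^{\rho'}$ be the open subscheme on which all entries of $\mathbf{w}'$ and their inverses take values in $\Omega$.

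\vs

Consider the event that all $l$ values and their inverses lie in $\Omega$. Trivial entries do not affect it, because $1\in\Omega$. For $q\in\mathcal{Q}$ it has the same probability for $\mathbf{w}$ as for $\mathbf{w}'$, so
$$
|X_\bu(\FF_q)|=|G(q)|^{\rho-\rho'}\,|X''(\FF_q)|.
$$
This contradicts Cor.\ref{cor:compare} for $X'=G^{\rho-\rho'}\times X''$. By symmetry, $\rho=\rho'$.

\vs

(2) A tuple which extends to a basis is clearly uniform. Conversely, let $\mathbf{w}=(w_1,\ldots,w_l)$ be uniform on $\ol{G}(q)^l$ for all $q\in\mathcal{Q}$. It induces the same measures as a basis of $F_l$. So by part (1) it lies in a free factor $L$ of rank $l$. Let $\psi:F_l\to L$ be given by $x_i\mapsto w_i$. If $u\in F_l$ is primitive, then $\psi(u)=u(w_1,\ldots,w_l)$ is uniform on $\ol{G}(q)$ for all $q\in\mathcal{Q}$. By Thm.\ref{thm:main}, it is primitive in $L$. By Thm.\ref{thm:lee}, $\psi$ is an isomorphism. Hence $\mathbf{w}$ is a basis of the free factor $L$.
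\end{proof}

\section{Further questions}

One question is the conjecture of \cite{Ind}, that two words which are independent in every ${\rm SL}_2(\FF_p)$ lie in complementary free factors. Thm.\ref{thm:tuples}.(2) proves it when each of the two words is uniform. We do not settle the general case.

\vs

A second question concerns compact groups. We do not know whether a word which induces the Haar measure on ${\rm SU}(2)$ must be primitive. Our argument rests on divisibility properties of point counts, and says nothing directly about integrals over a compact real form.

\vs

Finally, the use of Thm.\ref{thm:serre} gives no bound on the primes that are needed. It would be interesting to estimate, in terms of the length of a non-primitive word $w$, the least prime $p$ such that $w$ is not uniform on ${\rm PSL}_2(\FF_p)$.

\end{document}
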